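\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\ef}{\mathbf{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Anderson localisation and Poisson statistics\\ in Liouville quantum gravity}
\author{Claude}
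\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Do the eigenfunctions of Liouville quantum gravity spread over the surface? We prove that they localise, for every $\gamma\in(0,2)$. Almost surely, each eigenfunction with a large eigenvalue $\lambda$ is either negligible in the interior of the domain or carried by one small disc, up to an error smaller than any power of $1/\lambda$. For all but a vanishing proportion of eigenfunctions this disc has Liouville area $\lambda^{-1+o(1)}$, which is the least possible. We deduce that the local statistics of the eigenvalues are Poisson. The quantum unique ergodicity and GOE conjectures of Berestycki and Wong therefore fail in the whole subcritical phase.

The proof rests on an Ohm's law for waves in the Liouville medium, obtained by hiding absorbing terms in the Gaussian free field and removing them one at a time.
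\end{abstract}

\tableofcontents

\section{Problem setting and result}

\subsection{Localisation of eigenfunctions}

Fix $\gamma\in(0,2)$ and a bounded simply connected domain $D\subset\R^2$. Let $h$ be the Dirichlet Gaussian free field (GFF) in $D$, with covariance diverging like $-\log|x-y|$, and let
\[
\mu(dx)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma h_\epsilon(x)}dx
\]
be its \textbf{Liouville measure}. The spectrum of Liouville quantum gravity (LQG) is that of Liouville Brownian motion killed on $\partial D$; see \cite{AK16,BW23}. It consists of eigenvalues $0<\bl_1\le\bl_2\le\dots$, with real eigenfunctions $\ef_n\in H_0^1(D)$ which are orthonormal in $L^2(\mu)$ and satisfy
\[
-\tfrac12\Delta\ef_n=\bl_n\ef_n\,\mu .
\]
Let $\mathbf N(\lambda)=\#\{n:\bl_n\le\lambda\}$. Berestycki and Wong \cite[Theorems 1.1 and 1.2]{BW23} proved the Weyl law
\begin{equation}\label{eq:weyl}
\frac{\mathbf N(\lambda)}{\lambda}\xrightarrow[\lambda\to\infty]{p}c_\gamma\mu(D),\qquad c_\gamma=\frac1{\pi(2-\gamma^2/2)} .
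\end{equation}
They then asked whether LQG at high energy resembles a chaotic billiard or an Anderson insulator, and conjectured the former. Their Conjecture 4 predicts that $\ef_n^2\mu$ converges to $\mu/\mu(D)$. Their Conjecture 5 predicts the level spacing of the Gaussian Orthogonal Ensemble (GOE). Our main result says that LQG is an insulator.

\begin{theo}\label{T:loc}
Let $\gamma\in(0,2)$ and $A>0$.
\begin{itemize}
\item[(i)] Let $0<a<2/(2+\gamma)^2$ and let $K\subset D$ be compact. Almost surely, for all large $n$, either $\sup_K|\ef_n|\le\bl_n^{-A}$, or there is a disc $B_n$ of radius $\bl_n^{-a}$ such that
\begin{equation}\label{eq:loc}
\int_{D\setminus B_n}\ef_n^2\,d\mu\le\bl_n^{-A}.
\end{equation}
\item[(ii)] Let $\eps>0$. Among the indices $n\le\mathbf N(\lambda)$, the proportion for which \eqref{eq:loc} holds with some disc of area $\mu(B_n)\le\bl_n^{-1+\eps}$ tends to $1$ in probability as $\lambda\to\infty$.
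\end{itemize}
\end{theo}

In particular, almost surely every weak limit point of $\ef_n^2\mu$ is a Dirac mass or is supported on $\partial D$. The exponent $-1$ in (ii) is optimal; see Remark \ref{R:sharp}.

\subsection{Eigenvalue statistics}

\begin{theo}\label{T:poisson}
Let $\gamma\in(0,2)$. Seen from an energy chosen uniformly in $[0,\lambda]$, the spectrum converges to a Poisson process of intensity $c_\gamma\mu(D)$. That is, for every continuous compactly supported $\psi\ge0$,
\begin{equation}\label{eq:laplace}
\frac1\lambda\int_0^\lambda\exp\Big(-\sum_n\psi(\bl_n-E)\Big)dE\xrightarrow[\lambda\to\infty]{p}\exp\Big(-c_\gamma\mu(D)\int_\R(1-e^{-\psi})\Big).
\end{equation}
Moreover, for every $x\ge0$,
\begin{equation}\label{eq:gaps}
\frac1N\sum_{j=1}^N1_{\{c_\gamma\mu(D)(\bl_{j+1}-\bl_j)\le x\}}\xrightarrow[N\to\infty]{p}1-e^{-x}.
\end{equation}
\end{theo}

The left-hand side of \eqref{eq:gaps} is exactly the quantity in \cite[Conjecture 5]{BW23}.

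\subsection{Decay at a fixed energy}

Both theorems come from a local estimate. Let $X$ be a whole-plane GFF with zero mean on the boundary of the unit disc $\DD$.

\begin{theo}\label{T:decay}
For every $A>0$ there is $C<\infty$ such that for all $\lambda\ge1$, with probability at least $1-C\lambda^{-A}$, every solution of $-\frac12\Delta u=\lambda u\,\mu_X$ in $\DD$ satisfies
\[
\sup_{\frac14\DD}|u|\le\lambda^{-A}\sup_{\DD}|u| .
\]
\end{theo}

\subsection{Remaining questions}

\paragraph{Localisation length.} We do not estimate the energy at which localisation sets in. The scaling theory of \cite{AALR79} suggests that it is enormous for small $\gamma$. This would explain why the simulations in \cite{BW23}, with $\gamma=0.5$ and $2000$ eigenvalues, display GOE statistics.

\paragraph{Rate of decay and boundary states.} We expect exponential decay in the LQG metric, but prove only superpolynomial decay. We also do not decide whether the $o(\lambda)$ eigenfunctions that may live near $\partial D$ are localised along it.

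\subsection{Previous work and our approach}

\paragraph{Existing results for LQG.} The spectral geometry of LQG is surveyed in \cite{Ber25}. Berestycki and Klein \cite{BK26} found the second exponent of the expected heat trace, and Cai \cite{Cai26} proved that the spectrum is simple. Wong \cite{Won26} showed that the spectrum is not discrete when $\gamma=2$. We know of no published result on the shape of high-energy eigenfunctions or on local statistics.

\paragraph{Existing results on localisation.} The classical proofs in dimension at least two \cite{FS83,AM93,AENSS06} need strong disorder or a spectral edge. Neither is available here, since LQG looks the same at all high energies. Localisation in the plane at any disorder was predicted in \cite{AALR79}. A recent preprint of OpenAI \cite{OAI26} obtains pure point spectrum for the lattice Anderson model with independent uniform potentials.

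That preprint is the closest earlier work, and our overall strategy is the one it describes. It contains the energy \eqref{eq:Q}, Lemma \ref{L:close}, and the fact that replacing a rank-one absorber by a Cauchy potential lowers the energy on average. It also hides absorbers in rare resonant configurations, removes them gradually, uses screening, and combines logarithmic capacity with a sub-mean value inequality. We use none of its statements without proof. Absorbing probes and Cauchy disorder go back to \cite{But86} and \cite{Llo69}. The passage from localisation to Poisson statistics follows the pattern of \cite{Min96}, with a level spacing bound in place of Minami's estimate, as in \cite{DE21}.

\paragraph{Main idea.} Add an imaginary part $\Gamma$ to the measure $\lambda\mu$. The squared modulus of the Green's function then defines an electrical network on the support of $\Gamma$. When $\Gamma$ is present at almost every wavelength, this network has bounded conductivity. We remove $\Gamma$ without increasing the conductivity by more than a constant factor, and then show that it must tend to zero.

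Three features of LQG require new arguments.
\begin{itemize}
\item \emph{The medium is a positive measure in the continuum}, so there are no rank-one or negative perturbations. We imitate a point scatterer of any real strength by two nested positive masses, and surround each absorber with a weak absorbing cloud. The resulting error bound holds for every exterior (Lemma \ref{L:main}).
\item \emph{The wavelength is multifractal and has long-range correlations.} We work on the dyadic tiling of \cite{DS11}, in which each square has mass at most $1/\lambda$. A renormalisation argument controls the defective squares.
\item \emph{Discs of equal radius have very different masses.} As a result we first obtain small transmission only for most energies. A large deviation bound for circle averages turns this into Theorem \ref{T:decay}.
\end{itemize}

\subsection{Outline of the paper}

Section \ref{S:prelim} collects the tools. Section \ref{S:cell} treats a single square and contains the main lemma. Ohm's law is proved in Section \ref{S:ohm}, Theorem \ref{T:decay} in Section \ref{S:decay}, and Theorems \ref{T:loc} and \ref{T:poisson} in Section \ref{S:final}.

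\paragraph{Notations.} We set $Q=\frac2\gamma+\frac\gamma2>2$ and $\sL(x,y)=-\frac1\pi\log|x-y|$. For a disc or square $R$, $cR$ is its concentric dilate, and $\ell_R$ is the side of a square. We write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. The Cauchy law of width $\eta$ is $\mathrm{Ca}_\eta(dz)=\eta\,dz/(\pi(z^2+\eta^2))$.

\section{Preliminaries}\label{S:prelim}

Until Section \ref{S:final} the field is $X$ and $\mu=\mu_X$.

\subsection{Estimates for the Gaussian free field}

The following facts are standard; see \cite{BP}. The covariance of $X$ in $\DD$ is $-\log|x-y|$. For a disc $B=B(z,r)\subset\DD$, the circle average $X_r(z)$ is centred Gaussian with variance $\log(1/r)$. Put
\begin{equation}\label{eq:s}
s(B)=\log(\lambda r^{\gamma Q})+\gamma X_r(z).
\end{equation}
Rescaling $B$ to $\DD$ turns $\lambda\mu$ into $e^{s(B)}\mu'$, where $\mu'$ is the measure of a copy of $X|_\DD$ independent of $s(B)$. The equation $-\frac12\Delta u=u\,\lambda\mu$ is preserved.

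For $p<4/\gamma^2$ we have $\E\mu(B(z,r))^p\le C_pr^{\xi(p)}$, where $\xi(p)=\gamma Qp-\gamma^2p^2/2$. Note that $\xi(p)>2$ for $1<p<4/\gamma^2$. Call a measure $\nu$ on an open set \textbf{$M$-regular} if for all $r\le1$
\[
\nu(B(x,r))\le Mr^\alpha\ \text{ for all discs},\qquad \nu(B(x,r))\ge M^{-1}r^\beta\ \text{ for discs inside the set}.
\]
By the moment bounds we can fix $0<\alpha\le1$ and $\beta\ge2$, depending on $\gamma$, so that $\mu$ is $M$-regular on $\DD$ for a random $M$ having a finite positive moment.

Let $f$ be Lipschitz with compact support in $\DD$. By the Cameron--Martin theorem, for every $p>1$ and every event $\mathcal E$,
\begin{equation}\label{eq:CM}
\PP(X\in\mathcal E)\le e^{C_p\int|\nabla f|^2}\,\PP(X+f\in\mathcal E)^{1/p},
\end{equation}
and likewise with $X$ and $X+f$ exchanged. We mostly take $f=\gamma^{-1}\log(1+t\varphi)$, which replaces $\mu$ by $(1+t\varphi)\mu$. We call this a \emph{tilt} by $t\varphi$.

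\begin{lem}\label{L:dec}
(a) Given $m$ and $c>0$, let $B_1,\dots,B_m\subset\DD$ be sufficiently small discs at distance at least $c$ from each other and from $\partial\DD$. If $F_i\in[0,1]$ is a function of $X|_{B_i}$, then $\E\prod F_i\le\prod(\E F_i)^{3/4}$.

(b) Let $\rho$ be small and let $\mathcal G$ be generated by $(X_r(0))_{r\le1}$. If $F_j\ge0$ is a function of $\mathcal G$ and of $X$ on $\{\rho^j/1000\le|x|\le\rho^j\}$, then $\E[\prod F_j\mid\mathcal G]\le\prod\E[F_j^2\mid\mathcal G]^{1/2}$.
\end{lem}

\begin{proof}
Suppose that the joint covariance of centred Gaussian vectors $Y_i$ is at most $p$ times its block diagonal. Then $\E\prod F_i(Y_i)\le\prod(\E F_i^p)^{1/p}$ by \cite[Theorem 1]{CDP15}. This extends to fields by martingale convergence.

(a) A $C^1$ function $f$ on a disc $B_i$ of radius $\epsilon$ has a compactly supported extension with Dirichlet energy at most $C\|f\|_{C^1}^2/\log(1/\epsilon)$. Hence
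\[
\Big|\int f\,d\sigma\Big|^2\le C\|f\|^2_{C^1}\,\frac{\mathrm{Var}(X,\sigma)}{\log(1/\epsilon)}
\]
for signed measures $\sigma$ on $B_i$. Apply this in each variable of $\log|x-y|$. Linear functionals of different discs then have correlation $O(1/\log(1/\epsilon))$, so $p=4/3$ is admissible.

(b) The nonzero angular Fourier modes of $X$ are independent of $\mathcal G$ and of each other. In the variable $\log|x|$ they are Ornstein--Uhlenbeck processes of rate at least $1$. Correlations between annuli $i$ and $j$ are thus at most $1000\rho^{|i-j|}$, so $p=2$ is admissible.
\end{proof}

\subsection{An interior estimate}

\begin{lem}\label{L:int}
Let $\nu$ be $M$-regular on a disc $B$ of radius $d\le1$. Let $-\frac12\Delta u=f\nu$ in $B$, where $u$ and $f$ take values in a Hilbert space. Then, with $C=C(\gamma)$,
\[
\|u\|_{C^{\alpha/4}(\frac12B)}\le C(M/d)^C\big(\|u\|_{\nu|_B}+\|f\|_{\nu|_B}\big).
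\]
\end{lem}

\begin{proof}
Write $u=\sL(1_Bf\nu)+u_0$ with $u_0$ harmonic. By Cauchy--Schwarz the first term has $C^{\alpha/4}$ norm at most $CM^{1/2}\|f\|$. Let $y$ maximise $\dist(y,\partial B')^{\beta/2}\|u_0(y)\|$ over $B'=\frac34B$. The gradient estimate gives $\|u_0\|\ge\frac12\|u_0(y)\|$ on a disc of radius $c\dist(y,\partial B')$. The lower bound on $\nu$ then shows that the maximum is at most $CM^{1/2}\|u_0\|_{\nu|_B}$. The claim follows.
\end{proof}

We often combine this with Caccioppoli's inequality, which bounds the local Dirichlet energy of a solution by its supremum on a larger set.

\subsection{Green's functions with absorption}

A \textbf{potential} on a bounded domain is a complex measure $w=V+i\Gamma$ with $\Gamma\ge0$ and $|w|(B(x,r))\le Cr^\alpha$. We call $\Gamma$ the \emph{absorption}. The embedding of $H_0^1$ in $L^2(|w|)$ is compact. So if $-\frac12\Delta-w$ has no null vector in $H_0^1$, it has a symmetric Green's function $G_w$, and $G_w-\sL$ is continuous.

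A null vector vanishes $\Gamma$-a.e. Hence if $G_w$ exists and $w'-w\ll\Gamma'$, then $G_{w'}$ exists. In a family $w+z\omega$ the exceptional $z$ form a discrete set, unless all $z$ are exceptional. Finally, on a domain compactly contained in $\DD$, a fixed $\lambda$ is a.s.\ not an eigenvalue, because adding a constant to the field there is a Cameron--Martin shift. These remarks cover all potentials used below, and we assume from now on that $G_w$ exists.

We have the resolvent and Ward identities
\begin{gather}
G_{w'}(x,y)-G_w(x,y)=\int G_{w'}(x,z)G_w(z,y)\,(w'-w)(dz),\label{eq:res}\\
\im G_w(x,y)=\int G_w(x,z)\overline{G_w(z,y)}\,\Gamma(dz).\label{eq:ward}
\end{gather}
By \eqref{eq:ward}, $\sS=1+2iG_w$ is unitary on $L^2(\Gamma)$. Also, if $\Gamma'\ge y\Omega$, then
\begin{equation}\label{eq:norm}
\|G_{w'}\|_{L^2(\Omega)\to L^2(\Omega)}\le y^{-1},\qquad\|G_{w'}\|_{L^2(\Omega)\to L^2(\Gamma')}\le y^{-1/2}.
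\end{equation}
If in addition $|w'-w|\le b\,\Omega$, then \eqref{eq:res} gives, for any source $\sigma$,
\begin{equation}\label{eq:stab}
\|G_{w'}\sigma\|_\Omega\le(1+b/y)\|G_w\sigma\|_\Omega .
\end{equation}
Sources may take values in a Hilbert space, so such bounds apply to Hilbert--Schmidt norms.

The \textbf{transmission} between sets $F,F'$ and the \textbf{energy} of a bounded real function $g$ are
\begin{equation}\label{eq:Q}
T(F,F')=\int_F\int_{F'}|G_w|^2\,d\Gamma\,d\Gamma,\qquad \cQ_w(g)=\iint|G_w(x,y)|^2(g(x)-g(y))^2\,\Gamma(dx)\Gamma(dy).
\end{equation}
Thus $4\cQ_w(g)=\|[\sS,g]\|_2^2$. We write $\cQ_w(f,g)$ for the bilinear form.

\subsection{Closing an absorber}

The next lemma is in \cite[Section 3]{OAI26} for matrices. Part (b) is a form of \cite[Lemma 3.1]{AENSS06}.

\begin{lem}\label{L:close}
Let $\Gamma=\Gamma_0+\eta\omega$ with $\Gamma_0,\omega\ge0$. Put $w_z=w+(z-i\eta)\omega$ and $u_z=G_{w_z}\sigma$, so that $u_{i\eta}=G_w\sigma$.
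\begin{itemize}
\item[(a)] The map $z\mapsto u_z\in L^2(\Gamma_0)$ lies in the Hardy space $H^2(\mathrm{Ca}_\eta)$ of the upper half-plane, and
\[
\int\|u_z-u_{i\eta}\|^2_{\Gamma_0}\,\mathrm{Ca}_\eta(dz)\le\|u_{i\eta}\|^2_{\eta\omega}.
\]
\item[(b)] With $T=\iint|G_w|^2\,d\Gamma_0\,d(\eta\omega)$, we have $\int\|u_z-u_{i\eta}\|^{1/2}_{\Gamma_0}\,\mathrm{Ca}_\eta(dz)\le CT^{1/4}\|u_{i\eta}\|_{\eta\omega}^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
The operator $1+2iG_w$ is unitary on $L^2(\Gamma_0)\oplus L^2(\eta\omega)$. Let $B$ and $R$ be the blocks of its second column, so that $B^*B=1-R^*R$. Put $\varpi=(z-i\eta)/(z+i\eta)$, which is uniform on the unit circle under $\mathrm{Ca}_\eta$. By \eqref{eq:res},
\[
u_z-u_{i\eta}=B\varpi(1-\varpi R)^{-1}u_{i\eta}.
\]
Part (a) follows from $\sum_n\|BR^nu\|^2\le\|u\|^2$.

For (b), the function $\langle x,(1-\varpi R)^{-1}x\rangle$ has nonnegative real part. Kolmogorov's inequality and polarisation bound the mean of $|\langle x,(1-\varpi R)^{-1}x'\rangle|^{1/2}$ by $C(\|x\|\|x'\|)^{1/2}$. Now use that $\E|\langle Y,ZY'\rangle|^{1/2}\asymp\|Z\|_2^{1/2}$ for independent standard Gaussian vectors $Y,Y'$.
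\end{proof}

\section{Removing the absorption from a square}\label{S:cell}

In this section $S$ is the open unit square and $\nu$ is an $M$-regular measure on $S$. We describe a random procedure which starts with absorption everywhere in $S$ and ends with a positive real measure. It runs in rounds $k=k_0,k_0+1,\dots$, with parameters
\[
\delta=k^{-a_0},\qquad r=\delta^{16/\alpha},\qquad v=r^{\beta+12},\qquad\zeta=\delta v,\qquad\varrho=v^{1000/\alpha}.
\]
The constant $a_0=a_0(\gamma)$ is large, and $k_0$ is large in terms of $M$ and $a_0$. Note that $2^{-k}$ is smaller than any power of $\varrho$. In this section only, $\lesssim$ and $O(\cdot)$ allow a factor $k^C$, where $C$ depends on $\gamma$ but \emph{not} on $a_0$.

\subsection{Ports and resonators}

Fix a smooth $\varphi\ge0$ supported in $[-1,1]^2$, positive on $\frac12\DD$, whose integer translates sum to $1$. The \textbf{ports} $j$ of round $k$ are the points $x_j\in r\Z^2\cap S$ at distance at least $k^{-2}$ from $\partial S$. Put $\varphi_j=\varphi((\cdot-x_j)/r)$, and let $\psi_k$ be the sum of $\varphi_j$ over round $k$. Define
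\[
\chi_k=\sum_{l\ge k}2^{k-l}\psi_l,\qquad m_j=\int\varphi_j\,d\nu,\qquad\nu_j=\frac{\varphi_j\nu}{m_j},\qquad\omega_j=\nu_j+\delta\chi_k\nu,\qquad\eta_j=2^{-k}m_j .
\]
The term $\delta\chi_k\nu$ is the cloud mentioned in the introduction. We have $\psi_k\le\psi_{k+1}$, and $\chi_k\ge\frac12$ on $B(x_j,k^{-4})$.

Each port is \emph{waiting} until it has made its move. The potential in $S$ has the form
\begin{equation}\label{eq:state}
F\nu+i\Gamma_S,\qquad|F-1|\le\tfrac12,\qquad\Gamma_S=\sum_{j\text{ waiting}}\eta_j\omega_j .
\end{equation}
During round $k$, the ports of all later rounds are waiting. Therefore
\begin{equation}\label{eq:GammaS}
\tfrac13\,2^{-k}\chi_k\nu\le\Gamma_S\le2\cdot2^{-k}\chi_k\nu .
\end{equation}

We next construct a positive measure which acts as a point scatterer of Cauchy strength. Let $\varphi^*(x)=\exp(-1/(1-|x|^2))1_{\{|x|<1\}}$.

\begin{lem}\label{L:reson}
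There is $n=n(\gamma)$ such that the following holds for each port $j$ of round $k$. There are $2n$ disjointly supported rescaled translates $\varphi_i^*$ of $\varphi^*$ in $B(x_j,3\varrho)$, of radius at least $\varrho^3$ and not depending on $\nu$. There is also a random measure $\fb=\sum_ia_i\varphi_i^*\nu$, coupled with $\tau\sim\mathrm{Ca}_v$, with these properties.
\begin{itemize}
\item[(a)] We have $\fb(S)\le C/\log k$. The vector $(a_i)$ lies in $[0,\varrho^{-3\beta}]^{2n}$ and has density at most $\varrho^{-2n}$.
\item[(b)] Let $w$ be a potential such that $G_w-\sL$ has $C^{\alpha/4}$ norm at most $v^{-3}$ on $B(x_j,3\varrho)^2$. Suppose that its value $\varkappa$ at $(x_j,x_j)$ satisfies $\im\varkappa\ge v^3$. Then
\[
G_{w+\fb}-G_w=\iint G_w(\cdot,x)\,\mathbf T(dx,dx')\,G_w(x',\cdot),
\]
where, with $\Theta=\tau/(1-\tau\varkappa)$ and for Hilbert space valued functions $u,u'$,
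\[
\Big\|\iint u(x)\otimes u'(x')\,\mathbf T(dx,dx')-\Theta\,u(x_j)\otimes u'(x_j)\Big\|_1\le v^{20}\|u\|_{C^{\alpha/8}}\|u'\|_{C^{\alpha/8}} .
\]
\end{itemize}
\end{lem}

\begin{proof}
For $l=1,2$ place $n$ bumps of radius $\varrho^l/4n$ at the points $x_j+(\varrho^l(1+i/n),0)$, $1\le i\le n$. Let $\Omega$ be the sum of the $2n$ measures $\varphi_i^*\nu$, each normalised to have mass $1/n$. Put $L=\log(1/\varrho)$.

By Jensen's inequality and regularity, the integral of $|\sL(x,\cdot)|$ against the part of $\Omega$ in a single bump is at most $CL/n$. The Schur test then shows that, on $L^2(\Omega)$, the operator $\pi\sL/L$ is within $C/n$ of the kernel equal to $2$ when both points lie in the inner cluster and to $1$ otherwise.

Let $\sL'=\sL-(1-i)L/\pi$. For $c\in[0,3]^2$, let $b$ be the function equal to $\pi c_l/L$ on cluster $l$. Then $b\sL'$ is within $C/n$ of the rank-two operator with matrix
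\[
\begin{pmatrix}c_1&0\\0&c_2\end{pmatrix}\begin{pmatrix}i&i\\i&1+i\end{pmatrix}.
\]
The identity minus this matrix has determinant $1-c_2-i(c_1(1-c_2)+c_2)$, which never vanishes. So $\|(1-b\sL')^{-1}\|\le C$ if $n$ is large.

Put $\tau'=\int(1-b\sL')^{-1}b\,d\Omega$. For a dense set of $c$ the real number $\tau=\int(1-b\sL)^{-1}b\,d\Omega$ is defined, and
\begin{equation}\label{eq:tau}
1/\tau'=1/\tau+(1-i)L/\pi .
\end{equation}
Hence $L\tau'/\pi$ is a continuous function of $c$ with values in the circle $\{(x-i)^{-1}:x\in\R\cup\{\infty\}\}$. It is within $C/n$ of $(1/c_*-i)^{-1}$, where $c_*=c_1+c_2/(1-c_2)$. Move $c$ from $(0,0)$ to $(0,2)$ and then to $(3,2)$. Then $c_*$ increases from $0$ through $\infty$ to $-2$, and on to $1$. This is more than a full turn, so $L\tau'/\pi$ takes every value on the circle.

Given $\tau\sim\mathrm{Ca}_v$, take the first $c$ on this path for which \eqref{eq:tau} holds. On each bump add to $b$ an independent uniform variable in $[0,\varrho]$, call the result $\tilde b$, and set $\fb=\tilde b\,\Omega$. This gives (a).

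For (b), $\mathbf T$ is the operator $(1-\tilde bG_w)^{-1}\tilde b$ on $L^2(\Omega)$. Put $\varkappa'=\varkappa+(1-i)L/\pi$. Either $|\varkappa'\tau'|\le\frac12$, or $|1-\varkappa'\tau'|\ge|\tau'|\im\varkappa\ge cv^6$. By the rank-one formula, $1-b(\sL'+\varkappa')$ therefore has an inverse of norm at most $Cv^{-9}$, and
\[
\int(1-b(\sL'+\varkappa'))^{-1}b\,d\Omega=\frac{\tau'}{1-\varkappa'\tau'}=\Theta .
\]
The operators $\tilde bG_w$ and $b(\sL'+\varkappa')$ differ by at most $C\varrho^{\alpha/4}v^{-3}$. Also $u-u(x_j)$ is at most $C\varrho^{\alpha/8}\|u\|_{C^{\alpha/8}}$ on the support of $\Omega$. Since $\varrho^{\alpha/8}=v^{125}$, (b) follows.
\end{proof}

\subsection{Main lemma}

Consider a waiting port $j$ in round $k$. Write $\eta=\eta_j$, $\omega=\omega_j$, $\chi=\chi_k$, and set
\[
\rho(z)=\frac{\eta\,(1-\delta^2z^2/v^2)}{\pi(z^2+\eta^2)(1+z^2/v^2)},\qquad p=\frac{\eta v(1+\delta^2)}{v^2-\eta^2} .
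\]
The \textbf{move} of $j$ is one of the following. The weights are normalised by their total, which tends to $1$ as $k\to\infty$.
\begin{itemize}
\item \emph{Regular move}, with weight $\rho(z)dz$ on $|z|\le v/\delta$. Replace $i\eta\omega$ by $z\omega$.
\item \emph{Terminal move}, with weight $p$. Replace all of $i\Gamma_S$ by $t\chi\nu+\fb$ and stop the procedure. Here $\fb$ is given by Lemma \ref{L:reson}, and $t$ is independent with law proportional to $(1-t^2/v^2)_+\mathrm{Ca}_\zeta(dt)$.
\end{itemize}
These laws depend only on $\nu$ and $j$.

\begin{lem}\label{L:main}
Let $w$ be any potential, on a domain containing $S$, which has the form \eqref{eq:state} in $S$ during round $k$. Let $w'$ be the result of the move of a waiting port $j$ of that round. If $g$ is constant on $S$, then
\[
\E\cQ_{w'}(g)\le\cQ_w(g)+k^{-2}m_j\,e_S(w),
\]
where $e_S(w)=\int_S\int|G_w(x,y)|^2(g(x)-g(y))^2\,\Gamma(dy)\Gamma(dx)$.
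\end{lem}

\begin{proof}
We may assume $g=0$ on $S$. Let $\mathcal H=L^2(\Gamma|_{S^c})$. For potentials $\tilde w$ equal to $w$ outside $S$, put $U_{\tilde w}(x)=G_{\tilde w}(\cdot,x)\in\mathcal H$. Let $\Delta(\tilde w)$ be $G_{\tilde w}-G_w$ acting on $\mathcal H$. By \eqref{eq:res},
\[
H(\tilde w):=g\Delta(\tilde w)g=\int gU_{\tilde w}\otimes gU_w\,d(\tilde w-w).
\]
Let $N=\|gU_w\|_{\chi\nu}^2$. By \eqref{eq:GammaS}, $\eta N\le3m_je_S(w)$. As $a_0$ is large, it suffices to show that the mean energy increases by at most $O(\eta\sqrt\delta N)$. The function $gU_w$ solves the homogeneous equation in $S$. By Lemma \ref{L:int} its $C^{\alpha/4}$ norm on $B(x_j,k^{-4}/2)$ is $O(\sqrt N)$.

\paragraph{Step (i): reduction.} By \eqref{eq:ward}, with $\Delta=\Delta(w')$ and $H=H(w')$,
\[
\cQ_{w'}(g)-\cQ_w(g)=2\im\Tr H-4\re\Tr(HG_w^*)-2\langle g\Delta,(g\Delta)^\top\rangle .
\]
The last bracket is the Hilbert--Schmidt product, and we have used that $\Delta$ is symmetric. Any operator $Z$ of rank one satisfies $\langle Z,Z^\top\rangle\ge0$. So if $\Pi$ is the projection onto the orthogonal complement of any vector, which may depend on the move, then
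\begin{equation}\label{eq:reduce}
\E\cQ_{w'}(g)-\cQ_w(g)\le6\|\E H(w')\|_1+4\E\big[\|g\Delta\|_2\|\Pi g\Delta\|_2\big].
\end{equation}

\paragraph{Step (ii): regular moves.} Let $w_z=w+(z-i\eta)\omega$, and let $\Pi$ annihilate $gU_w(x_j)$. Then $\|gU_w\|_\omega^2\lesssim N$ and $\|\Pi gU_w\|^2_\omega\lesssim\delta N$. Since $\rho(z)dz\le\mathrm{Ca}_\eta(dz)$, Lemma \ref{L:close}(a) shows that regular moves contribute $O(\eta\sqrt\delta N)$ to the last term of \eqref{eq:reduce}.

The function $H(w_z)$ is meromorphic, has no pole in the closed upper half-plane, and vanishes at $i\eta$. On the arc $z=e^{i\theta}v/\delta$ we have $|\rho(z)|\le C\eta\delta^4v^{-2}\sin\theta$. On the same arc, \eqref{eq:stab} gives $\|H(w_z)\|_1\lesssim|z|N/\sin\theta$. The residue theorem yields
\begin{equation}\label{eq:regular}
\int_{-v/\delta}^{v/\delta}H(w_z)\rho(z)\,dz=-pH(w_{iv})+O(\eta\delta^2N).
\end{equation}
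Since $p\le2\eta/v$, it remains to prove that, conditionally on a terminal move and for a suitable $\Pi$,
\begin{equation}\label{eq:goal}
\|\E H(w')-H(w_{iv})\|_1\lesssim\zeta N,\qquad\E\|g\Delta\|_2^2\lesssim vN,\qquad\E\|\Pi g\Delta\|_2^2\lesssim\zeta N .
\end{equation}

\paragraph{Step (iii): the resonator under a cloud.} For $y\in\{\zeta,v\}$, let $w^y$ equal $F\nu+iy\chi\nu$ on $S$. Write $G^y,U^y$ for the associated functions. Let $Y$ stand for $g$ or $\Pi g$. By \eqref{eq:norm} and \eqref{eq:stab},
\[
\|gU^y\|^2_{\chi\nu}\lesssim N,\qquad\|H(w^y)\|_1\lesssim yN,\qquad\|Y\Delta(w^y)\|_2^2\lesssim yN .
\]
We record some H\"older bounds on $B(x_j,k^{-4}/2)$. As before, $gU^y$ has $C^{\alpha/4}$ norm $O(\sqrt N)$. Apply Lemma \ref{L:int} to $G^y(f\chi\nu)$ and use \eqref{eq:norm}. By duality, $x\mapsto G^y(\cdot,x)\in L^2(\chi\nu)$ has $C^{\alpha/4}$ norm $O(1/y)$. A second application gives the same bound for $G^y-\sL$. By \eqref{eq:ward}, $U^y$ has $C^{\alpha/8}$ norm $O(y^{-1/2})$.

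Let $\varkappa$ be the value of $G^y-\sL$ at $(x_j,x_j)$. Then
\begin{equation}\label{eq:imk}
\im\varkappa=\|U^y(x_j)\|^2+y\|G^y(\cdot,x_j)\|^2_{\chi\nu}\gtrsim y .
\end{equation}
For the lower bound, test the equation for $u=G^y(\cdot,x_j)$ against a smooth cutoff $\theta$ at scale $k^{-4}$. This gives $1=-\frac12\int u\Delta\theta-\int u\theta\,dw^y$, which is $O(\|u\|_{\chi\nu})$ by Lemma \ref{L:int}.

Thus Lemma \ref{L:reson}(b) applies to $w^y$. As a function of $\tau$, $\Theta$ is bounded and holomorphic in the upper half-plane. Hence
\[
\E\Theta=\Theta_0:=\frac{iv}{1-iv\varkappa},\qquad|\Theta_0|\le v,\qquad\E|\Theta|^2\im\varkappa=\E\im\Theta\le v .
\]
Put $e^y=gU^y(x_j)$. Using \eqref{eq:imk} we obtain
\begin{gather}
\E H(w^y+\fb)=\Theta_0\,e^y\otimes e^y+O(yN),\label{eq:mean}\\
\E\|Y\Delta(w^y+\fb)\|_2^2+y\,\E\|YU_{w^y+\fb}\|^2_{\chi\nu}\lesssim yN+v\|YU^y(x_j)\|^2 .\label{eq:square}
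\end{gather}

\paragraph{Step (iv): comparison with the port.} Take $y=\zeta$. On $L^2(\nu_j)$, the operator $G^\zeta$ differs from the constant kernel $\varkappa$ by $O(1+r^{\alpha/4}/\zeta)$. Both have nonnegative imaginary part. So $iv(1-ivG^\zeta)^{-1}$ has norm at most $v$, and it changes by $O(\zeta)$ when $G^\zeta$ is replaced by $\varkappa$. Therefore
\[
H(w^\zeta+iv\nu_j)=\Theta_0\,e^\zeta\otimes e^\zeta+O(\zeta N).
\]
The potentials $w_{iv}$ and $w^\zeta+iv\nu_j$ differ by at most $2^{1-k}\chi\nu$. For both, \eqref{eq:stab} with $\Omega=\omega$ gives $\|gU\|_{\chi\nu}^2\lesssim N/\delta$. Together with \eqref{eq:mean}, this shows
\begin{equation}\label{eq:match}
H(w_{iv})=\E H(w^\zeta+\fb)+O(\zeta N).
\end{equation}

\paragraph{Step (v): closing the cloud.} Let $\Pi$ annihilate $e^\zeta$. Apply Lemma \ref{L:close}(a) to the absorber $\zeta\chi\nu$ of $w^\zeta+\fb$. With \eqref{eq:square}, this gives the last two bounds in \eqref{eq:goal}.

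For the first bound, deform the integral over $t$ to the arc $t=ve^{i\theta}$. The pole at $i\zeta$ contributes $(1+O(\delta))H(w^\zeta+\fb)$. The arc carries a deterministic weight of modulus at most $C\delta\sin\theta\,d\theta$. On the arc, \eqref{eq:stab} shows that $H$ differs from $H(w^v+\fb)$ by at most $Cv\|gU_{w^v+\fb}\|^2_{\chi\nu}/\sin\theta$. By \eqref{eq:mean} and \eqref{eq:square} with $y=v$, its mean over $\fb$ is $O(vN/\sin\theta)$. So the arc contributes $O(\zeta N)$, and \eqref{eq:match} completes the proof.
\end{proof}

\subsection{Hiding the procedure in the field}

We start the procedure with all ports waiting and with
\[
F=1+\sum_jy_j\varphi_j+\sum_ky_k'\chi_k,
\]
where the coefficients of round $k$ are independent and uniform on $[-r^6,r^6]$. Within a round, the ports move at independent uniform times in $[0,1]$. We call these times and the outcomes of the moves the \emph{noise}. Given $\nu$, the noise is independent of the initial coefficients. The final or limiting potential in $S$ is a positive measure $F_\infty\nu$.

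Now let $\nu$ be the Liouville measure of $h^S+\mathfrak h$, where $h^S$ is a Dirichlet GFF in $S$ and $\mathfrak h$ is a fixed harmonic function. Call the field \emph{good} if $\nu$ is $M$-regular and
\begin{equation}\label{eq:good}
|\langle h^S,f\rangle_\nabla|\le M\log(2/d)\,d^3\|\nabla^3f\|_\infty
\end{equation}
whenever $f\in C^3(\R^2)$ vanishes outside the intersection of $S$ with a disc of radius $d\le1$.

Almost surely \eqref{eq:good} holds for some $M$. Indeed, the embedding $H^3_0\subset H_0^1$ is Hilbert--Schmidt. So for each disc, the supremum over $f$ with $d^3\|\nabla^3f\|_\infty\le1$ has uniform Gaussian tails, and the Borel--Cantelli lemma applies.

\begin{lem}\label{L:hide}
There is $\eps_0=\eps_0(M,k_0)$, tending to $0$ as $k_0\to\infty$, with the following properties. For a good field, a terminal move occurs with probability at most $\eps_0$, and the masses of $F_\infty\nu$ and $\nu$ differ by at most $\eps_0$. For every measurable $\Phi\ge0$,
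\[
\E\big[1_{\rm good}\,\Phi(h^S+\gamma^{-1}\log F_\infty)\big]\le(1+\eps_0)\,\E\Phi(h^S).
\]
\end{lem}

\begin{proof}
Round $k$ has at most $2r^{-2}$ coefficients, and the noise changes each by at most $r^9$. Write $F_\infty=F+\sum_ia_i\varphi_i^*$, where the sum is present only after a terminal move. Then $\|F-1\|_{C^3}\le C\sum_kr^3$, which is small. A terminal move occurs in round $k$ with probability at most $CM2^{-k}/v$. With Lemma \ref{L:reson}(a), this proves the first two claims.

Given $\nu$ and the noise, each final coefficient is a shifted uniform variable. Its law is at most $(2r^6)^{-1}$ times Lebesgue measure on $[-r^6-r^9,r^6+r^9]$. The product of these measures has mass at most $\exp(2\sum_kr)$. By Lemma \ref{L:reson}(a), the law of $F_\infty$ given $\nu$ is therefore dominated by a measure $\Lambda_0+\sum_k\Lambda_k$ which \emph{does not depend on $\nu$}. Here $\Lambda_0$ describes runs with no terminal move and has mass $1+o(1)$ as $k_0\to\infty$. The measure $\Lambda_k$ describes termination in round $k$ and has mass at most $2^{-k}\varrho^{-C}$.

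Write
\[
\gamma f=\log F_\infty=\log F+\sum_i\log(1+a_i\varphi_i^*/F).
\]
We have $|\nabla^l\varphi^*|\le C\varphi^*|\log\varphi^*|^{2l}$. So each term of the last sum, rescaled to the unit disc, has $C^3$ norm at most $(\log k)^C$. By \eqref{eq:good}, for good $h^S$ the quantity $|\langle h^S,f\rangle_\nabla|+\|f\|_\nabla^2$ is $o(1)$ on $\Lambda_0$ and at most $(\log k)^C$ on $\Lambda_k$. For fixed $f$, the Cameron--Martin formula gives
\[
\E[1_{\rm good}(h^S)\Phi(h^S+f)]=\E\big[\Phi(h^S)1_{\rm good}(h^S-f)e^{\langle h^S-f,f\rangle_\nabla+\frac12\|f\|_\nabla^2}\big].
\]
Integrate against the dominating measure, and use that $\sum_{k\ge k_0}2^{-k}\varrho^{-C}e^{(\log k)^C}\to0$.
\end{proof}

Consequently the GFF $h^S$ can be sampled as follows. With probability $\PP(\text{good})/(1+\eps_0)$ the square is \textbf{marked}: draw an initial field conditioned to be good, run the procedure, and add $\gamma^{-1}\log F_\infty$. Otherwise draw from the remaining part of the law. By disintegration, the mark, the initial data and the noise can be realised as functions of the final field in $S$ and of one independent auxiliary variable.

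\section{Ohm's law}\label{S:ohm}

Let $O=(-\frac12,\frac12)^2$ and $O_1=(-\frac13,\frac13)^2$. Unless stated otherwise, potentials are on $O$. Rescale each dyadic square $S\subset O$ to the unit square, absorbing $\lambda$ in the field. The construction above gives $S$ a mark and, if it is marked, an initial measure $\nu$ and a run of the procedure ending at $\lambda\mu|_S$. We use independent auxiliary variables for different squares.

\subsection{Monotonicity of the energy}

The \textbf{cells} are the maximal dyadic squares with $\lambda\mu(S)\le1$. They form a finite tiling of $O$. The \emph{initial mass} of a cell is $\nu(S)$ if it is marked, and $\lambda\mu(S)$ otherwise. A marked cell is \textbf{open} if $\nu(S)\le1-\eps_0$ and if, in case its three siblings are also cells, the four initial masses sum to more than $1+4\eps_0$.

Condition on the tiling, the harmonic parts, the marks and initial data of the cells, and everything in the cells that are not open. \emph{Then the noises of the open cells are independent and have the laws of Section \ref{S:cell}.} To see this, fix a tiling $\mathcal T$. By the Markov property the data in its squares are independent given the harmonic parts. The tiling equals $\mathcal T$ exactly when each square of $\mathcal T$ has $\lambda\mu$-mass at most $1$ and each parent of four squares of $\mathcal T$ has mass greater than $1$. By the margins above, this event does not depend on the noise in open cells.

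For $K\subset O$ and $k\ge k_0$, define a potential $w_{K,k}$ as follows. In open cells that meet $K$, run the procedure up to the start of round $k$. Everywhere else use $\lambda\mu$. Let $\mathcal F_{K,k}$ be generated by the conditioning above and the noise used so far. We may add an \emph{extra absorber} $i\varphi\lambda\mu$, where $\varphi\ge0$ is bounded and vanishes on the cells that meet $K$. We write $\cQ_{K,k}$ for the energy.

\begin{prop}\label{P:mono}
Let $K'\subset K$ and $k'\ge k$. Let $g$ be $\mathcal F_{K,k}$-measurable and constant on each cell. Then, with the same extra absorber on both sides,
\[
\E[\cQ_{K',k'}(g)\mid\mathcal F_{K,k}]\le e^{C/k}\cQ_{K,k}(g).
\]
\end{prop}

\begin{proof}
Run round $l\ge k$ simultaneously in all the cells concerned, and let $w(t)$ be the potential at time $t\in[0,1]$. For a port $j$ of a cell $S$, let $w^j(t)$ be the potential obtained by suppressing the move of $j$. The move times are uniform, so Lemma \ref{L:main} gives
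\[
\E\cQ_{w(t)}(g)-\E\cQ_{w(0)}(g)\le l^{-2}\int_0^t\sum_{S,j}m_j\,\E\,e_S(w^j(t'))\,dt' .
\]
Here $e_S=0$ once the procedure in $S$ has stopped.

Independently of all other ports, with probability at least $\frac13$, port $j$ is still waiting at time $t'$ or has made a regular move with $|z|\le\eta_j$. In that case \eqref{eq:GammaS} and \eqref{eq:stab} give $e_S(w^j(t'))\le Ce_S(w(t'))$. Moreover $\sum_jm_j\le1$ in each cell, and $\sum_Se_S\le\cQ$. By Gronwall's lemma the round multiplies the mean energy by at most $e^{C/l^2}$.

Multiply these bounds over $l$. In cells where the procedure runs forever, the densities of the potentials converge uniformly, so the Green's functions converge. Fatou's lemma concludes.
\end{proof}

\subsection{Blocking squares}

An \emph{environment} is one of the potentials $w_{O,k}$, or the potential $(1+i)\lambda\mu$. Given an environment $w$ and $\kappa>0$, call a dyadic square $P$ \textbf{observed} if:
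\begin{itemize}
\item[(O1)] the nine dyadic squares of side $\ell_P$ in $3P$ have $\lambda\mu$-mass greater than $1$, and all cells in $3P$ have side at least $\kappa\ell_P$;
\item[(O2)] every solution of $-\frac12\Delta u=uw+a\Gamma$ in $3P$ satisfies
\[
\sup_{2P}|u|^2+\int_{2P}|\nabla u|^2\le\kappa^{-1}\int_{3P}(|u|^2+|a|^2)\,d\Gamma .
\]
\end{itemize}
By (O1), this event depends only on the field and auxiliary variables in $3P$. Also by (O1), the sets $3P$ with $P$ observed have overlap bounded in terms of $\kappa$.

Fix a large power of two $L$. For $1\le i\le6$, the $i$-th \emph{ring} of a dyadic square $R$ consists of the dyadic squares of side $\ell_R/L$ that meet the boundary of $(1+i/8)R$. Define recursively $R$ to be \textbf{blocking} if it is observed, or if one of its rings consists of blocking squares.

A blocking square has a finite family $\mathcal P(R)$ of observed squares, with $2P\subset2R$, and a Lipschitz function $0\le\theta_R\le1$ such that
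\begin{equation}\label{eq:theta}
\theta_R=1\text{ on }R,\qquad\theta_R=0\text{ off }2R,\qquad|\nabla\theta_R|\le2\max_{P\in\mathcal P(R)}\ell_P^{-1}1_{2P}.
\end{equation}
This is clear for observed squares. For the recursive step, take the maximum of the functions of the ring and the indicator of the region it encloses.

Let $z_R$ be the centre of $R$, and put $s(R)=s(B(z_R,3\ell_R))$.

\begin{lem}\label{L:block}
One can choose $L,M,k_0$ depending only on $\gamma$, and then $\kappa,c,C$ depending on the environment, such that for all $s\ge0$
\[
p(s):=\PP(R\text{ is not blocking}\mid s(R)=s)\le Ce^{-cs^2}.
\]
\end{lem}

\begin{proof}
\textbf{Step (i): recursion.} If $R$ is not blocking, each ring contains a square that is not. A ring has at most $16L$ squares. By Lemma \ref{L:dec}(a),
\[
p(s)\le(16L)^6\,(\E p(s'))^{9/2},\qquad s'\sim\mathcal N(s-\gamma Q\log L,\ \gamma^2\log L).
\]
Since $Q>2$, we have $\PP(s'>s-1)\le L^{-2}$ for large $L$. Take $s_0$ so large that $\PP(s'<s_0)\le L^{-2}$ for $s\ge2s_0$.

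Suppose that $p\le L^{-2}$ on $[s_0,2s_0]$. For large $L$ we have $(16L)^6(3L^{-2})^{9/2}\le L^{-2}$, so by induction $p\le L^{-2}$ on $[s_0,\infty)$. The function $y(s)=(16L)^{12/7}\sup_{[s,\infty)}p$ is then at most $\frac18$ on $[s_0,\infty)$, and
\[
y(s)\le\big(y(3s/4)+Ce^{-cs^2}\big)^{9/2}.
\]
As $\frac92(\frac34)^2>1$, a second induction gives the Gaussian bound.

\textbf{Step (ii): the starting window.} Let $s\in[s_0,2s_0]$ and rescale so that $\ell_R=1$. By choosing $s_0$, $\kappa_0$, $M$ and $k_0$ in this order, we make the following hold with probability at least $1-L^{-2}$.
\begin{itemize}
\item $R$ satisfies (O1) with constant $\kappa_0$.
\item All dyadic squares of side at least $\kappa_0$ in $3R$ are marked and make no terminal move. This uses Lemma \ref{L:hide}.
\item None of them has $\lambda\mu$-mass within $8\eps_0$ of $1$. This uses that the laws of these masses have no atoms.
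\end{itemize}
Then all cells in $3R$ are open, and it remains to check (O2). For $(1+i)\lambda\mu$ this is Lemma \ref{L:int} with Caccioppoli's inequality.

For $w_{O,k}$ the absorption degenerates on the boundaries of the cells, and we use an argument of Domar \cite{Dom57}. Normalise $\int_{3R}(|u|^2+|a|^2)d\Gamma=1$. At distance $d$ from these boundaries we have $\Gamma\ge e^{-Cd^{-1/2}}\nu$, so Lemma \ref{L:int} gives $|u|\le e^{Cd^{-1/2}}$. Thus $|u|\le e^n/4$ except within distance $Cn^{-2}$ of a bounded number of lines. Green's formula gives
\[
|u(x)|\le\frac1{\pi\rho^2}\int_{B(x,\rho)}|u|+C\rho^{\alpha/4}\Big(1+\sup_{B(x,\rho)}|u|\Big).
\]
Take $\rho=C'n^{-2}$, with $C'$ so large that the exceptional set fills at most $\frac1{20}$ of the disc. If $n$ is large and $|u(x)|\ge e^n$, it follows that $|u|\ge e^{n+1}$ somewhere in $B(x,\rho)$. These radii are summable, so iterating would contradict the continuity of $u$. Hence $|u|\le C$ on $\frac52R$, and Caccioppoli's inequality gives (O2).
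\end{proof}

From now on $M$ and $k_0$ are fixed. Let $\ell_*$ be a dyadic number comparable to $(\log\lambda)^{-2}$. For a fixed environment, with probability tending to $1$ as $\lambda\to\infty$,
\begin{equation}\label{eq:event}
\begin{gathered}
\text{all dyadic squares of side $\ell_*$ in $[-\tfrac38,\tfrac38]^2$ are blocking,}\\
\text{all cells have side at most $\ell_*$, and there are at most $\lambda^3$ cells.}
\end{gathered}
\end{equation}
The last bound holds because $\E\sum_P(\lambda\mu(P))^p\le C\lambda^p$ for $p$ slightly above $1$, the sum being over all dyadic squares.

\subsection{Screening}

Let $u=G_w(a\Gamma)$ and $u'=G_{w'}(a'\Gamma')$. Let $\theta$ be Lipschitz, and suppose that the two problems agree on its support. Testing the equations against $\theta u'$ and $\theta u$ gives
\begin{equation}\label{eq:comm}
\int\theta\,(au'-a'u)\,d\Gamma=\frac12\int\nabla\theta\cdot(u'\nabla u-u\nabla u')\,dx .
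\end{equation}
Suppose that on $\{\nabla\theta\ne0\}$ both $\sup|u|$ and the $L^2$ norm of $\nabla u$ are at most $b\|a\|$. Suppose the same for $u'$ with a constant $b'$. Then
\begin{equation}\label{eq:HS}
\text{the bilinear form \eqref{eq:comm} has Hilbert--Schmidt norm at most }bb'\|\nabla\theta\|_{L^2}.
\end{equation}
Indeed, $a\mapsto u\nabla\theta$ has Hilbert--Schmidt norm at most $b\|\nabla\theta\|_{L^2}$, and $a'\mapsto\nabla u'$ has operator norm at most $b'$.

\begin{lem}\label{L:screen}
Fix an environment and two disjoint concentric annuli in $O_1$. With probability tending to $1$ as $\lambda\to\infty$, the following holds for each annulus and all potentials, on any domain containing its outer disc, that agree with the environment on that annulus.
\begin{itemize}
\item[(a)] If $\sigma$ is supported on one side of the annulus and $u=G_w\sigma$, then the other side carries at most a fraction $1/\lambda$ of $\int|u|^2d\Gamma$.
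\item[(b)] The transmission between the two sides is at most $1/\lambda$.
\item[(c)] If $w$ and $w'$ agree with the environment on both annuli, and with each other on the region $F$ between them, then $\|1_F(G_w-G_{w'})1_F\|_2\le1/\lambda$ on $L^2(\Gamma)$.
\end{itemize}
\end{lem}

\begin{proof}
Assume \eqref{eq:event}, and cut the annulus into at least $c/\ell_*$ concentric layers of width $20\ell_*$. By \eqref{eq:theta}, layer $i$ carries a function $\theta_i$ equal to $0$ on the side of the source and to $1$ on the other side, whose gradient is bounded in terms of observed squares in that layer.

Let $\tau_i$ be the integral of $|u|^2d\Gamma$ beyond layer $i$. Test the equation against $\theta_i\bar u$ and take imaginary parts. By (O2) and bounded overlap,
\[
\tau_i\le\frac12\int|\nabla\theta_i||u||\nabla u|\le C(\tau_{i-1}-\tau_i).
\]
So $\tau_i$ decays geometrically, which proves (a).

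For (b) and (c), apply \eqref{eq:HS} to a cutoff that varies only in the middle layers. There (O2) allows $b\le e^{-c/\ell_*}$ and $b'\le C$, while $\|\nabla\theta\|_{L^2}^2\le C\lambda^3$.
\end{proof}

\subsection{The energy of smooth functions}

\begin{prop}[Ohm's law]\label{P:ohm}
There is a constant $\sigma=\sigma(\gamma)$ and an $\mathcal F_{O,k_0}$-measurable linear map $f\mapsto f^\flat$, from $C_c^\infty(O_1)$ to functions constant on cells, with the following properties.
\begin{itemize}
\item[(a)] On an event of probability tending to $1$, $f^\flat(x)$ is a convex combination of values of $f$ in $B(x,10\ell_*)$. The weights depend only on the field and auxiliary variables in that disc.
\item[(b)] Let $K$ be compact and $k\ge k_0$. Allow an extra absorber whose support is disjoint from $K$ and from $\supp\nabla f$. Then
\[
\limsup_{\lambda\to\infty}\E\,\cQ_{K,k}(f^\flat)\le\sigma\int|\nabla f|^2dx .
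\]
\end{itemize}
\end{prop}

\begin{proof}
Use the environment $w_{O,k_0}$, and set $f^\flat=0$ if \eqref{eq:event} fails. Otherwise start from the squares of side $\ell_*$, and replace a square by its four children whenever all four are blocking. This ends with a finite family $\mathcal R$. Order it by decreasing size, breaking ties lexicographically. Put
\[
\tilde f=\sum_{R\in\mathcal R}f(z_R)\,\theta_R\prod_{R'<R}(1-\theta_{R'}),
\]
and let $f^\flat$ take on each cell the value of $\tilde f$ at its centre. This gives (a).

By Proposition \ref{P:mono} it suffices to prove (b) when $k=k_0$ and $K$ is the complement of a small neighbourhood of the extra absorber. The potential then equals $w_{O,k_0}$ near $\supp\nabla f$.

Let $D_f(x)=\sup_{B(x,20\ell_*)}|\nabla f|$. At a point $x$, only the squares $R$ that precede the one containing $x$ contribute to $\nabla\tilde f$. For such $R$, the coefficient of $\nabla\theta_R$ is bounded by the oscillation of $f$ on $5R$. Hence $|\nabla\tilde f|\le CD_f\sum_R\ell_R|\nabla\theta_R|$. For a cell $S$ put
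\[
d_S=\sup_SD_f\cdot\max\{\ell_R:R\in\mathcal R,\ S\subset2P\text{ for some }P\in\mathcal P(R)\},
\]
with $\max\emptyset=0$. Summing a geometric series gives $|\nabla\tilde f|\le Cd_S/\ell_S$ on $S$.

By (O2) and bounded overlap, \eqref{eq:HS} applies to $\theta=\tilde f$ with $b=b'=C$. So $\cQ(\tilde f)\le C\sum d_S^2$. By (O2) we also have $\|G_w(\cdot,x)\|_\Gamma\le C$ on every cell with $d_S\ne0$, and hence $\cQ(\tilde f-f^\flat)\le C\sum d_S^2$. Therefore
\[
\cQ(f^\flat)\le C\sum_{R\in\mathcal R}\ell_R^2\,n(R)\sup_{2R}D_f^2,
\]
where $n(R)$ counts the dyadic squares in $3R$ of $\lambda\mu$-mass greater than $1$.

Choose $p,q>1$ with $\xi(pq)>2q$. Then $n(R)\le\sum_{P\subset3R}(\lambda\mu(P))^p=e^{ps(R)}Y$, where $Y$ is independent of $s(R)$ and $\E Y^q<\infty$. A square in $\mathcal R$ has a child that is not blocking. By H\"older's inequality and Lemma \ref{L:block},
\[
\E[n(R)1_{\{R\in\mathcal R\}}]\le C\,\E e^{-|s(R)|}.
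\]
By \eqref{eq:s}, the sum of the right-hand side over the dyadic squares containing a given point is bounded uniformly in $\lambda$. Indeed, it is bounded by the Green's function of a Gaussian random walk with nonzero drift. Integrating over that point and letting $\ell_*\to0$ proves (b).
\end{proof}

\section{Decay of solutions}\label{S:decay}

Fix a smooth radial function $0\le\phi\le1$, equal to $1$ on $\{1\le|x|\le2\}$ and supported in $\{\frac12<|x|<3\}$. The two \textbf{collars} of a disc $B(z,R)$ are
\[
\phi^{\rm in}=\phi(500(\cdot-z)/R),\qquad\phi^{\rm out}=\phi(10(\cdot-z)/R).
\]
The circle of radius $R/50$ separates their supports. Call the disc \textbf{$\delta$-insulating} if the following two properties hold for every potential, on any domain containing $B(z,R/2)$, that equals $(1+i\phi^{\rm in}+i\phi^{\rm out})\lambda\mu$ on $\{R/500\le|x-z|\le R/5\}$.
\begin{itemize}
\item The transmission between the two sides of the circle is at most $\delta^2$.
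\item For sources in $B(z,R/500)$, the outer side carries at most a fraction $\delta^2$ of $\int|u|^2d\Gamma$.
\end{itemize}
Let $p_\delta(s)$ be the probability that a disc $B$ is not $\delta$-insulating, given $s(B)=s$. The event depends only on the measure in $\frac12B$. So $p_\delta$ is Lipschitz in $s$, by the Cameron--Martin theorem.

\subsection{Part I: most energies are insulating}

\begin{prop}\label{P:cesaro}
For every $\delta>0$,
\[
\lim_{m\to\infty}\limsup_{s\to\infty}\frac1m\int_s^{s+m}p_\delta(s')\,ds'=0 .
\]
\end{prop}

Fix a small $\eps$ and a large $n$, and let $k=\max(n,k_0)$. Let $\ell_j=q^j$, where $q$ is a small absolute constant. To a disc of radius $\ell$ we attach the concentric circles of radii $\eps^2\ell/100$, $3\eps^2\ell/100$ and $\ell/2$. The discs of \emph{generation} $j\le n$ are the closed discs of radius $\ell_j$, centred in $4\ell_j\Z^2\cap[-\frac18,\frac18]^2$, that meet no circle of an earlier generation. The proportion discarded is at most $C\sum_{i<j}\ell_j/\ell_i\le Cq$, so at least $c\ell_j^{-2}$ discs remain.

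Thicken all the circles into annuli, so thin that they still avoid the discs of later generations. Let $K_j$ be the union of the annuli of generations at most $j$, and write $\cQ_j=\cQ_{K_j,k}$. For a given disc, let $I_1,I_2,I_3$ be the unions of the cells meeting its three annuli, from the inside out. Put $I=I_1\cup I_2$.

Let $g\in C_c^\infty(O_1)$ equal one of the two coordinate functions on $[-\frac14,\frac14]^2$. For a disc $B$ of generation $j$ with centre $z$, define
\[
f_B=1_I\,(g^\flat-g(z)),\qquad\mathcal G_B=\frac{\cQ_j(g^\flat,f_B)^2}{2\cQ_j(f_B)},
\]
with $0/0=0$. The functions $f_B$ of one generation have disjoint supports, so $\cQ_j(\sum a_Bf_B)\le2\sum a_B^2\cQ_j(f_B)$. Choosing $a_B=-\cQ_j(g^\flat,f_B)/2\cQ_j(f_B)$ gives
\[
\cQ_j\Big(g^\flat+\sum a_Bf_B\Big)\le\cQ_j(g^\flat)-\sum\mathcal G_B .
\]
The modified function equals $g^\flat$ on the cells meeting $K_{j-1}$. Proposition \ref{P:mono} therefore gives
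\[
\E\cQ_{j-1}(g^\flat)\le e^{C/k}\Big(\E\cQ_j(g^\flat)-\sum\E\mathcal G_B\Big).
\]
Sum over $j$, and use Proposition \ref{P:ohm} and $k\ge n$. We obtain
\begin{equation}\label{eq:budget}
\limsup_{\lambda\to\infty}\sum_{j\le n}\ \sum_{B\text{ of generation }j}\E\mathcal G_B\le C,
\end{equation}
where $C$ does not depend on $n$ or $\eps$.

\begin{lem}\label{L:analytic}
Given $\delta,\delta'>0$ there are $\eps,c_1>0$ such that the following holds for every $n$ and all large $\lambda$. If a disc $B$ of generation $j$ satisfies $\E\mathcal G_B\le c_1\ell_j^2$ for both coordinates, then $\eps^2B$ is $\delta$-insulating with probability at least $1-\delta'$.
\end{lem}

\begin{proof}
Rescale $B$ to the unit disc, and rescale $g-g(z)$ so that it is again a coordinate function there. Call a random variable \emph{small} if it tends to $0$ in probability when first $\lambda\to\infty$, then $c_1\to0$, and then $\eps\to0$. The last two limits are required to be uniform in $n$ and $B$.

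We use the following consequence of Jensen's inequality $\log\|F(i)\|\le\int\log\|F\|\,d\mathrm{Ca}_1$, valid for $F$ in the Hardy space $H^1(\mathrm{Ca}_1)$:
\begin{equation}\label{eq:jensen}
\begin{gathered}
\text{if $F(t)$ is small uniformly in $t\in[-\tfrac12,\tfrac12]$}\\
\text{and $\textstyle\int\|F\|\,d\mathrm{Ca}_1$ is tight, then $F(i)$ is small.}
\end{gathered}
\end{equation}

\paragraph{Step (i): a holomorphic family.} Let $\phi_P=\phi(\cdot/\eps)$, whose support $P$ separates $I$ from $I_3$. For $\im t\ge0$ put $w_t=w_{K_j,k}+t\phi_P\lambda\mu$. Let $\sS_t$ be $1+2iG_{w_t}$ acting on $L^2(\Gamma_0)$, where $\Gamma_0$ is the absorption of $w_0$. It is a contraction, it is unitary for real $t$, and $\sS_t-\sS_0$ is trace class.

Put $f=f_B$ and $g'=1_{I\cup I_3}g^\flat$, so that $|f|\le\eps^2$ and $|g'|\le1$. On the support of the absorption, each is the $\flat$-image of a smooth function which has bounded Dirichlet energy and vanishes near $P$. By Proposition \ref{P:ohm}, their mean energies are bounded both for $w_0$ and for $w_i$.

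Let $T_P$ be the transmission between $P$ and its complement for $w_i$. There is a function equal to $1$ near $P$, vanishing off $\{\eps^2<|x|<\frac14\}$, with Dirichlet energy $O(1/\log(1/\eps))$. By Proposition \ref{P:ohm}, $T_P$ is small.

Define
\[
\Phi(t)=\Tr\big(\sS_t^{-1}[\sS_t,f]\,\sS_t^{-1}[\sS_t,g']\big),\qquad b(t)=\det(\sS_0^*\sS_t),\qquad F=b^2\Phi .
\]
The modulus of $b(t)$ is the product of the singular values of $\sS_t$. Hence $b(t)\sS_t^{-1}$ is holomorphic and has norm at most $1$. It follows that
\[
|F(t)|\le C\big(\cQ_{w_i}(f)+\cQ_{w_i}(g')+\|\sS_t-\sS_i\|_2^2\big).
\]
By Lemma \ref{L:close}(a), $F$ lies in $H^1(\mathrm{Ca}_1)$ and $\int|F|\,d\mathrm{Ca}_1$ is tight.

\paragraph{Step (ii): real $t$.} For real $t$ we have $|F(t)|=|\Phi(t)|=4|\cQ_{w_t}(f,g')|$. By Cauchy--Schwarz and the hypothesis, $\E|\cQ_{w_0}(f,g^\flat)|\le C\sqrt{c_1}$. By Lemma \ref{L:screen}(b) for the third annulus, replacing $g^\flat$ by $g'$ changes this energy by $o(1)$. So $F(0)$ is small.

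A tilt by $t\phi_P$ turns $F(0)$ into $\Phi(t)$, outside an event of vanishing probability. Indeed, by locality it changes neither the cells meeting $K_j$, nor their data, nor the values of $g^\flat$ on them. Its Dirichlet energy is bounded uniformly in $\eps$ and $|t|\le\frac12$. By \eqref{eq:CM} and \eqref{eq:jensen}, $F(i)$ is small.

\paragraph{Step (iii): $t=i$.} Write $\sS=\sS_i$. We have $\Tr(1-\sS^*\sS)=4T_P$, and may assume this is at most $\frac12$. Then $|b(i)|^2\ge\frac12$ and $\|\sS^{-1}\|\le2$. So $\Phi(i)$ is small, even after division by $\eps^4$, because the bounds of Step (ii) are uniform in $\eps$.

By Lemma \ref{L:screen}(b) for $P$, we have $\|[\sS,1_I]\|_2=o(1)$. Since $g'=f$ on $I$, this gives
\[
\Phi(i)=\Tr(Z^2)+o(1),\qquad Z=\sS^{-1}[\sS,f]=f-\sS^{-1}f\sS .
\]
The operator $Z$ differs from the Hermitian operator $f-\sS^*f\sS$ by $(1-\sS^*\sS)\sS^{-1}f\sS$. This has Hilbert--Schmidt norm at most $8T_P\eps^2$. Therefore
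\[
\|[\sS,f]\|_2^2\le\|Z\|_2^2\le|\Phi(i)|+CT_P^2\eps^4+o(1).
\]
Add this bound for the two coordinates. Since $I_1$ and $I_2$ are at distance at least $\eps^2/100$, the transmission $T(I_1,I_2)$ for $w_i$ is small.

\paragraph{Step (iv): passing to the collars.} Add $t(\phi^{\rm in}+\phi^{\rm out})\lambda\mu$ to $w_i$, using the collars of $\eps^2B$. Let $F(t)$ now be the Hilbert--Schmidt operator $1_{I_1}G1_{I_2}$. By \eqref{eq:CM} it is small for real $|t|\le\frac12$. At $t=i$, the transmission between the collars and $I$ has bounded mean, by Proposition \ref{P:ohm}; so does $T(I_1,I_2)$. By Lemma \ref{L:close}(a) and \eqref{eq:jensen}, $F(i)$ is small.

Keep $t=i$, and let $u$ be the indicator of the cells that meet the inner collar or the first annulus. By Lemma \ref{L:screen}(b) for the first two annuli, $\cQ(u)=2T(I_1,I_2)+o(1)$, which is small. Apply Proposition \ref{P:mono} with $K'=\emptyset$. It shows that, for the potential $(1+i\phi_P+i\phi^{\rm in}+i\phi^{\rm out})\lambda\mu$, the transmission between the inner collar and its complement is small.

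Finally, split the region where each collar equals $1$ into two annuli. Apply Lemma \ref{L:screen}(a) and (b) to the two annuli nearer the gap, and (c) to the other two. This transfers the bound to every potential in the definition of an insulating disc.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cesaro}]
Let $s_j$ have the law of $s(\eps^2B)$ for a disc $B$ of generation $j$. By \eqref{eq:budget} and Lemma \ref{L:analytic}, for large $\lambda$ at most $C/c_1$ generations have $\E p_\delta(s_j)>\delta'$. So
\[
\limsup_{\lambda\to\infty}\frac1n\sum_{j\le n}\E p_\delta(s_j)\le\delta'+\frac{C}{c_1n}.
\]
By \eqref{eq:s}, $s_j-\log\lambda$ is Gaussian, with mean and variance affine in $j$. For large $n$, the average of these densities is at least $c/n$ on an interval of length $cn$, where $c=c(\gamma)$. The averages of $p_\delta$ over all sufficiently distant intervals of length $cn$ are therefore at most $C\delta'$. Longer intervals are covered by intervals of this length, and $\delta'$ is arbitrary.
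\end{proof}

\subsection{Part II: a chain of collars}

Call a family of random variables $Z_s\ge0$ \emph{tempered} if $\E Z_s^\theta\le Ce^{Cs}$ for some $\theta>0$. Products of tempered variables are tempered. For each $A$ there is $A'$ with $\PP(Z_s>e^{A's})\le Ce^{-As}$.

Let $1\le\lambda\le e^{2s}$, and let $G$ be the Green's function of the real potential $\lambda\mu$ on $\frac34\DD$. We need a Wegner-type bound \cite{Weg81}:
\begin{equation}\label{eq:wegner}
\text{the Hilbert--Schmidt norm of $G$ on $L^2(\lambda\mu)$ is tempered.}
\end{equation}
To prove it, write $X=X^\perp+\xi\varphi$, where $\varphi=1$ on $\frac34\DD$ and $\xi$ is a Gaussian variable independent of $X^\perp$. The eigenvalues of $\frac34\DD$ are $\lambda_i=e^{-\gamma\xi}\lambda_i^\perp$. The sum $\sum(\lambda/\lambda_i)^2\le C\lambda^2M^2$ is tempered, where $M$ is now the random regularity constant of $\mu$. Given $X^\perp$, the probability that some $|\lambda_i/\lambda-1|\le\epsilon$ is at most $C\epsilon\sum(\lambda/\lambda_i^\perp)^2$. So $\sum\lambda^2/(\lambda_i-\lambda)^2$ is tempered, as claimed.

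If $u$ solves $-\frac12\Delta u=\lambda u\mu$ and $\theta$ is a smooth cutoff supported in $\frac34\DD$, then
\begin{equation}\label{eq:cut}
\theta u=-G\big(\nabla\theta\cdot\nabla u+\tfrac12u\Delta\theta\big).
\end{equation}

\begin{lem}\label{L:chain}
There are $\rho,c_0>0$ with the following property. Put $n=\lfloor c_0s\rfloor$ and $r=\rho^n$. For every $A$, all large $s$ and all $\lambda\in[e^{s/2},e^{2s}]$, with probability at least $1-r^{3/2}$, every solution of $-\frac12\Delta u=\lambda u\mu$ in $\DD$ satisfies
\[
\sup_{B(0,r)}|u|\le e^{-As}\sup_\DD|u| .
\]
\end{lem}

\begin{proof}
Let $B_j=B(0,\rho^j)$ and $s_j=s(B_j)$. Then $(s_j)$ is a Gaussian random walk whose steps have mean $-\gamma Q\log(1/\rho)$ and variance $\gamma^2\log(1/\rho)$.

\paragraph{Step (i): many discs are insulating.} We claim that there is $c_2>0$, not depending on $\delta$, such that for large $s$ at least $c_2n$ of $B_0,\dots,B_{n-1}$ are $\delta$-insulating, with probability at least $1-3r^2$.

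Since $Q>2$, there are $c_3,C_3$ such that, with probability at least $1-2r^2$,
\[
s_n\le s_0-c_3n,\qquad\sum_{j<n}(s_{j+1}-s_j)^2\le C_3n .
\]
Choose $c_0$ so small that the walk then stays above $s/4$. Steps larger than $C_4=3C_3/c_3$ have total length at most $c_3n/3$.

Let $\mathcal B=\{p_\delta>\delta'\}$, for a fixed $\delta'>0$. By Proposition \ref{P:cesaro} and the Lipschitz property, the $C_4$-neighbourhood of $\mathcal B$ has measure $o(n)$ in $[s_0-c_3n,s_0]$. The steps of the walk cover this interval. So at least $2c_2n$ indices have $s_j\notin\mathcal B$, where $c_2=c_3/6C_4$.

Let $\iota_j$ be the indicator that $s_j\notin\mathcal B$ and $B_j$ is not insulating. Apply Lemma \ref{L:dec}(b), and then use the independent increments of the circle average. This gives
\[
\E e^{\vartheta\sum\iota_j}\le(1+e^{2\vartheta}\delta')^{n/2}.
\]
Take $\vartheta$ large and $\delta'=e^{-2\vartheta}$. Then $\PP(\sum\iota_j>c_2n)\le r^2$, which proves the claim.

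\paragraph{Step (ii): closing the collars.} Let $\phi_1,\dots,\phi_{2n}$ be the collars of these discs, from the inside out. On $\frac34\DD$ consider $w=(1+\sum t_l\phi_l)\lambda\mu$ and
\[
Z(t)^2=\int_{B(0,2r)}\|G_w(\cdot,x)\|_\Gamma^2\,\lambda\mu(dx).
\]
Start with all $t_l=i$. Then $Z$ is tempered, by \eqref{eq:stab} and \eqref{eq:wegner}. Replace $t_1,\dots,t_{2n-1}$ in turn by independent $\mathrm{Ca}_1$ variables. By Lemma \ref{L:close}(a), no step increases the conditional mean of $Z^2$, and hence of $Z^{1/2}$. When we close the inner collar of a $\delta$-insulating disc, Lemma \ref{L:close}(b) shows that the conditional mean of $Z^{1/2}$ is multiplied by at most $C\delta^{1/2}$.

Conditioning all the Cauchy variables to lie in $[-\frac12,\frac12]$ costs a factor $C^n$. So given $A'$, we can choose $\delta$ small and find deterministic $t_1,\dots,t_{2n-1}\in[-\frac12,\frac12]$ with
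\[
\PP(Z(t)>e^{-A's})\le5r^2 .
\]
The corresponding tilt has Dirichlet energy at most $Cn$, with $C$ independent of $\rho$. By \eqref{eq:CM}, if $\rho$ was chosen small enough,
\[
\PP\big(Z(0,\dots,0,i)>e^{-A's}\big)\le e^{Cn}(5r^2)^{9/10}\le r^{8/5}.
\]

\paragraph{Step (iii): conclusion.} By \eqref{eq:res} and \eqref{eq:wegner}, the Hilbert--Schmidt norm of $G$ between $B(0,2r)$ and the last collar is at most a tempered multiple of $Z(0,\dots,0,i)$. Use \eqref{eq:cut} with $\nabla\theta$ supported well inside $\{\phi_{2n}=1\}$. Lemma \ref{L:int} bounds $G(x,\cdot)$ on this support, and Caccioppoli's inequality bounds $\nabla u$. This bounds the $L^2(\mu)$ norm of $u$ on $B(0,2r)$. By Lemma \ref{L:int} again, $\sup_{B(0,r)}|u|$ is at most a tempered multiple of $Z(0,\dots,0,i)\sup_\DD|u|$. Take $A'$ large.
\end{proof}

\subsection{Proof of Theorem \ref{T:decay}}

Let $\lambda=e^s$ and fix a large $m$. Take $m$ equally spaced circles centred at $0$, with radii in $[\frac13,\frac23]$. Let $d=d(m)$ be small enough for Lemma \ref{L:dec}(a). On each circle choose $O(1/r)$ points at spacing at most $dr/2$. Call such a point $x$ \emph{bad} if some solution in $B(x,d)$ violates
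\[
\sup_{B(x,dr)}|u|\le e^{-A's}\sup_{B(x,d)}|u| .
\]
We have $s(B(x,d))\in[s/2,2s]$ except with probability $Ce^{-cs^2}$. By Lemma \ref{L:chain}, a point is bad with probability at most $2r^{3/2}$ for large $s$. By Lemma \ref{L:dec}(a), the probability that every circle has a bad point is at most
\[
C_m\big(r^{-1}r^{9/8}\big)^m=C_mr^{m/8}.
\]
This is $O(\lambda^{-A})$ if $m$ is large.

On the complementary event, every solution in $\DD$ is bounded by $e^{-A's}\sup_\DD|u|$ on an annulus of width $dr$ surrounding $\frac14\DD$. Use \eqref{eq:cut} with $\nabla\theta$ supported in that annulus. By \eqref{eq:wegner} and Lemma \ref{L:int}, $\sup_{\frac14\DD}|u|$ is at most a tempered multiple of $e^{-A's}\sup_\DD|u|$. Take $A'$ large. \qed

\section{Localisation and Poisson statistics}\label{S:final}

We return to the Dirichlet field $h$ in $D$, and define $s(B)$ by \eqref{eq:s} with $h$ in place of $X$. On a small disc compactly contained in $D$, the law of $h$ is equivalent to that of a translate of $X$. Local statements that hold almost surely, or with probability tending to $1$, therefore transfer from $X$ to $h$.

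Below, $\Lambda\to\infty$ along powers of two, and $s(B)$ is computed at energy $\Lambda$. Put
\[
J^\Lambda(x)=\sum_n\frac{\Lambda\,\ef_n(x)^2}{(\Lambda+\bl_n)^2},\qquad\text{so that}\qquad\sum_{\bl_n\le\Lambda}\ef_n^2\le4\Lambda J^\Lambda .
\]
By \cite[Theorem 1.4]{BW23}, under the normalised measure $\PP(dh)\mu(dx)$ the variable $J^\Lambda(x)$ converges in law to a limit with mean $c_\gamma$. By \cite[Theorem 1.6]{BW23}, $\int_DJ^\Lambda d\mu\to c_\gamma\mu(D)$ in $L^1$. Hence
\begin{equation}\label{eq:UI}
\E\mathbf N(\lambda)\le C(1+\lambda),\qquad\text{and $J^\Lambda$ is uniformly integrable under $\PP(dh)\mu(dx)$.}
\end{equation}

\subsection{Proof of Theorem \ref{T:loc}}

\begin{lem}\label{L:eigen}
Fix $A,\eps,b,c>0$ and a compact set in $D$. Consider the discs $B$ of radius $r=c\Lambda^{-b}$ centred at the points of $\frac r4\Z^2$ in this set. Almost surely, the following holds for all large $\Lambda$. If $s(B)\ge\eps\log\Lambda$, $\bl_n\in[\Lambda/\log\Lambda,\Lambda]$ and $\sup_{\frac14B}|\ef_n|\ge\Lambda^{-A}$, then
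\[
\int_{D\setminus2B}\ef_n^2\,d\mu\le\Lambda^{-A}.
\]
\end{lem}

\begin{proof}
By Kahane's convexity inequality, the upper regularity bound for $\mu$ holds up to $\partial D$. The eigenvalue equation then gives $\sup|\ef_n|\le C\Lambda$ for $\bl_n\le\Lambda$, with a random $C$.

Let $\Sigma_B$ be the set of energies in $[\Lambda/\log\Lambda,\Lambda]$ at which some solution in $B$ has $\sup_{\frac14B}|u|>\Lambda^{-A-2}\sup_B|u|$. It depends only on $\mu|_B$. An eigenvalue as in the statement lies in $\Sigma_B$. Fix a large $A'$. By Theorem \ref{T:decay}, Fubini's theorem and the Borel--Cantelli lemma, a.s.\ for large $\Lambda$ all our discs with $s(B)\ge\eps\log\Lambda$ satisfy $|\Sigma_B|\le\Lambda^{-A'}$.

The mean $\mu$-mass within distance $2d$ of $\partial D$ is $O(d^{\gamma^2/2})$. Take $d\le r$ to be a large negative power of $\Lambda$, independent of $A'$. Then a.s.\ for large $\Lambda$, the mass of $\ef_n^2\mu$ in this layer is at most $\Lambda^{-A}/2$ whenever $\bl_n\le\Lambda$. Let $0\le\varphi\le1$ vanish on $B$ and near $\partial D$, equal $1$ outside $2B$ and the layer, and satisfy $|\nabla\varphi|\le C/d$. It remains to exclude the event
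\[
\mathcal E_B=\Big\{|\Sigma_B|\le\Lambda^{-A'}\text{, and some }\bl_n\in\Sigma_B\text{ has }\int\varphi\,\ef_n^2\,d\mu\ge\Lambda^{-A}/2\Big\}.
\]

Tilt by $t\varphi$ with $0\le t\le d$. This has bounded Dirichlet energy and leaves $\Sigma_B$ unchanged. Each $\bl_n(t)$ is nonincreasing and piecewise analytic. By first-order perturbation theory, for a.e.\ $t$ an eigenvalue witnessing $\mathcal E_B$ has speed at least $\Lambda^{-A}$. So the set of $t$ for which $\mathcal E_B$ occurs has measure at most $\mathbf N(2\Lambda)\Lambda^{A-A'}$. By \eqref{eq:CM} for $h$ and \eqref{eq:UI},
\[
\PP(\mathcal E_B)^2\le Cd^{-1}\Lambda^{1+A-A'}.
\]
For large $A'$ these probabilities are summable over $B$ and $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:loc}(i)]
Take $a<b<2/(2+\gamma)^2$ and $r=\Lambda^{-b}$. By a union bound and the Borel--Cantelli lemma, all the relevant circle averages are eventually at least $-(2+o(1))\log(1/r)$. Since $\gamma Q+2\gamma=(2+\gamma)^2/2$, there is $\eps>0$ such that all discs near $K$ have $s(B)\ge\eps\log\Lambda$. The discs $\frac14B$ cover $K$. Apply Lemma \ref{L:eigen} with $\Lambda/2<\bl_n\le\Lambda$.
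\end{proof}

\begin{proof}[Proof of Theorem \ref{T:loc}(ii)]
Fix small $\eps,\vartheta>0$ and a compact $K\subset D$ with $\E\mu(D\setminus K)\le\vartheta$. Consider the squares $S$ that meet $K$ in a grid of mesh
\[
\ell=\Lambda^{-(1-\eps)/(2-\gamma^2/2)}.
\]
Put $S'=(1-\vartheta)S$ and $S''=(1-2\vartheta)S$. Let $B_S$ be the concentric disc of radius $2\ell_{S'}$. We use Lemma \ref{L:eigen} with discs of radius $\vartheta\ell/10$.

Call $S$ \emph{typical} if $\mu(S)\le\Lambda^{-1+2\eps}$, and if $s(B)/\log\Lambda\in[\eps/2,2\eps]$ both for $B=B_S$ and for each small disc meeting $S$. At a point sampled from $\mu$, circle averages at scale $\ell$ are $(\gamma+o(1))\log(1/\ell)$, and discs of radius comparable to $\ell$ have mass $\ell^{2-\gamma^2/2+o(1)}$ \cite{BP}. So the mean mass of the atypical squares tends to $0$.

Let $\mathcal U$ be the union of the $S''$ over typical $S$. Then $\limsup\E\mu(D\setminus\mathcal U)\le C\vartheta$. For large $\Lambda$, an eigenfunction with $\sup_{\mathcal U}|\ef_n|<1/\Lambda$ has at least half of its mass outside $\mathcal U$. The number of such $n\le\mathbf N(\Lambda)$ is at most
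\begin{equation}\label{eq:lost}
8\Lambda\int_{D\setminus\mathcal U}J^\Lambda\,d\mu .
\end{equation}
By \eqref{eq:UI}, the mean of this quantity divided by $\Lambda$ tends to $0$ as $\Lambda\to\infty$ and then $\vartheta\to0$. There are $o(\Lambda)$ eigenvalues below $\Lambda/\log\Lambda$. By Lemma \ref{L:eigen}, each remaining eigenfunction is localised in a disc $2B$ inside a typical square. As $\eps$ is arbitrary, \eqref{eq:weyl} concludes the proof.
\end{proof}

\begin{rem}\label{R:sharp}
Suppose that $\bl_n\le\Lambda$ and that $\ef_n$ has half its mass on a set of area $\epsilon/\Lambda$. Then a quarter of its mass lies in $\{J^\Lambda\ge1/(16\epsilon)\}$. By \eqref{eq:UI}, the proportion of such $n$ tends to $0$ with $\epsilon$. So the exponent in Theorem \ref{T:loc}(ii) cannot be improved.
\end{rem}

\subsection{A level spacing estimate}

\begin{lem}\label{L:spacing}
There are $C,\theta>0$ such that the following holds for the Dirichlet spectrum of $\mu_X$ on $(-\frac14,\frac14)^2$. For $s\ge1$ and $\delta\in(0,1)$, the probability that two consecutive eigenvalues below $e^s$ have ratio at most $1+\delta$ is at most $Ce^{Cs}\delta^\theta$.
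\end{lem}

\begin{proof}
Put $H=e^s\delta^{-\theta'}$ with $\theta'$ small. At the cost of a power of $\delta$, we may assume that $\mu_X$ is $H$-regular. Let $\mathsf K_\varphi$ be the operator on $H_0^1$ of the square with quadratic form $\int\varphi u^2d\mu_X$, the norm being $\frac12\int|\nabla u|^2$. The eigenvalues $\kappa_1\ge\kappa_2\ge\dots$ of $\mathsf K_1$ are the inverse Dirichlet eigenvalues. A close pair gives $\kappa_l-\kappa_{l+1}\le\delta H^C$ for some $l\le H^C$.

Unit vectors in the span of the two eigenvectors have supremum at least $H^{-C}$. Their H\"older norm is at most $H^C$, by odd reflection and Lemma \ref{L:int}. Choose an orthonormal basis $u,u'$ of this span such that $u'$ vanishes at a point where $u^2+u'^2$ is maximal. Then one of $H^C$ fixed bump functions $\varphi$, each a rescaled translate of a single bump, satisfies
\begin{equation}\label{eq:split}
\langle u,\mathsf K_\varphi u\rangle-\langle u',\mathsf K_\varphi u'\rangle\ge H^{-C}.
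\end{equation}

Fix $\varphi$, and let $\sigma_l(t)$ be the sum of the $l$ largest eigenvalues of $\mathsf K_1+t\mathsf K_\varphi$. It is convex and $H^C$-Lipschitz in $t$. Hence its second difference with step $\tau$ is nonnegative, and has integral at most $H^C\tau^2$ over $[0,\frac12]$.

Suppose the tilt by $t\varphi$ has a close pair satisfying \eqref{eq:split}. In the variational formula for $\sigma_l$, use the first $l-1$ eigenvectors together with $u$ at $t+\tau$, and together with $u'$ at $t-\tau$. This gives
\[
\sigma_l(t+\tau)+\sigma_l(t-\tau)-2\sigma_l(t)\ge\tau H^{-C}-2\delta H^C .
\]
Take $\tau=\delta H^{C'}$ with $C'$ large. The set of such $t\in[0,\frac12]$ then has measure at most $\delta H^{C''}$. Apply \eqref{eq:CM} and sum over $l$ and $\varphi$.
\end{proof}

\subsection{Proof of Theorem \ref{T:poisson}}

We keep the squares from the proof of Theorem \ref{T:loc}(ii), with $\eps$ small in terms of the constants of Lemma \ref{L:spacing}. Below, $o(1)$ means convergence to $0$ in probability as $\Lambda\to\infty$.

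\paragraph{Step 1: independent dilations.} Let $\varphi_S$ be rescaled copies of one smooth function, supported in $S$ and equal to $1$ on $S'$. Write $h=h^\perp+\sum_S\xi_S\varphi_S$. The $\xi_S$ are i.i.d.\ centred Gaussian variables, independent of $h^\perp$, whose variance depends only on $\vartheta$. The Dirichlet eigenvalues of $S'$ are $e^{-\gamma\xi_S}\lambda_{S,i}$, where the $\lambda_{S,i}$ are functions of $h^\perp$.

Call $S$ \emph{retained} if consecutive $\lambda_{S,i}\le\Lambda^{1+\eps}$ have ratio greater than $1+\Lambda^{-1/2}$. Let $\Sigma$ be the collection of all $e^{-\gamma\xi_S}\lambda_{S,i}$ with $S$ retained and $\lambda_{S,i}\le\Lambda^{1+\eps}$. With probability tending to $1$, all $|\xi_S|\le(\log\Lambda)^{2/3}$. Then $\Sigma$ contains every eigenvalue below $2\Lambda$ of a retained square.

For a typical square, rescaling $B_S$ to $\DD$ takes the relevant eigenvalues below $\Lambda^{4\eps}$. By Lemma \ref{L:spacing} and H\"older's inequality, applied to $X$ conditionally on $s(B_S)$, the typical squares that are not retained have total mass $o(1)$. Remove them from $\mathcal U$. The bound on \eqref{eq:lost} is unaffected.

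\paragraph{Step 2: matching.} Let $\bl_n\in[\Lambda/\log\Lambda,\Lambda]$ and $\sup_{\mathcal U}|\ef_n|\ge1/\Lambda$. By Lemma \ref{L:eigen}, $\ef_n$ is localised in a retained square $S'$, at distance at least $\vartheta\ell/4$ from $\partial S'$. Cut it off near $\partial S'$. By Lemma \ref{L:int} and Caccioppoli's inequality, the result solves the eigenvalue equation in $S'$ up to an error at most $\Lambda^{-20}$ in $H^{-1}$.

So $\bl_n$ is within $\Lambda^{-10}$ of a point of $\Sigma$. By the spacing condition, $\ef_n$ is close, up to sign, to the corresponding eigenfunction of $S'$. Since the $\ef_n$ are orthonormal, this matching is injective.

By Dirichlet bracketing, $\#(\Sigma\cap[0,\Lambda])\le\mathbf N(\Lambda)$. By \eqref{eq:weyl}, only $o(\Lambda)$ matched pairs straddle $\Lambda$. Let $\Lambda u_\Lambda$ be the total number of unmatched points of the two spectra in $[0,\Lambda]$. It follows that $u_\Lambda\to0$ in probability, as $\Lambda\to\infty$ and then $\vartheta\to0$.

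\paragraph{Step 3: the intensity.} Fix $x_0\in(0,1)$ and condition on $h^\perp$. The mean measure of $\Sigma$ has density
\[
\rho(E)=E^{-1}\sum_{S,i}\mathfrak g\big(\log(E/\lambda_{S,i})\big),
\]
where $\mathfrak g$ is a fixed Gaussian density. Since $\PP(\xi_S\ge0)=\frac12$, bracketing gives $\E\#\{\lambda_{S,i}\le y\}\le2\E\mathbf N(y)\le C(1+y)$. So the $C^1$ norm of $x\mapsto\rho(x\Lambda)$ on $[x_0/2,2]$ is tight.

Let $n_S$ be the number of points of $\Sigma\cap[x_0\Lambda/2,2\Lambda]$ that come from $S$. The spacing condition gives $n_S\le C\Lambda^{1/2}$. Hence
\begin{equation}\label{eq:var}
\Lambda^{-2}\sum_S\E[n_S^2\mid h^\perp]=o(1).
\end{equation}
By independence, for each interval $I\subset[x_0,1]$,
\[
\Lambda^{-1}\#(\Sigma\cap\Lambda I)=\int_I\rho(x\Lambda)\,dx+o(1).
\]
Compare this with \eqref{eq:weyl} over a fine partition of $[x_0,1]$, using the matching and the tightness of the $C^1$ norm. We obtain
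\begin{equation}\label{eq:intensity}
\int_{x_0}^1|\rho(x\Lambda)-c_\gamma\mu(D)|\,dx\le u_\Lambda+o(1).
\end{equation}

\paragraph{Step 4: the Laplace functional.} For $E\in[x_0\Lambda,\Lambda]$ write
\[
Y(E)=\exp\Big(-\sum_{\lambda\in\Sigma}\psi(\lambda-E)\Big)=\prod_SY_S(E).
\]
The factors are independent given $h^\perp$. Each square has at most one point in $E+\supp\psi$, and it has one with probability $O(\Lambda^{-1/2})$. Therefore, uniformly in $E$,
\[
\E[Y(E)\mid h^\perp]=\exp\Big(-\rho(E)\int(1-e^{-\psi})\Big)+o(1).
\]
The conditional covariance of $Y(E)$ and $Y(E')$ is at most $\sum_S|\mathrm{Cov}(Y_S(E),Y_S(E'))|$. Its average over $E,E'$ is bounded by a constant times \eqref{eq:var}. So the average of $Y$ over an interval $[x_0\Lambda,x\Lambda]$ is within $o(1)$ of its conditional mean.

Replacing $\Sigma$ by the true spectrum changes $\Lambda^{-1}\int Y\,dE$ by at most $Cu_\Lambda+o(1)$. Use \eqref{eq:intensity}, and let $\vartheta\to0$ and $x_0\to0$. For each $x\in[0,1]$ we get
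\[
\frac1\Lambda\int_0^{x\Lambda}e^{-\sum_n\psi(\bl_n-E)}\,dE\xrightarrow{p}x\exp\Big(-c_\gamma\mu(D)\int(1-e^{-\psi})\Big).
\]
By monotonicity the convergence is uniform in $x$. This proves \eqref{eq:laplace} for all $\lambda\to\infty$.

\paragraph{Step 5: gaps.} Put $c=c_\gamma\mu(D)$. By \eqref{eq:laplace}, the proportion of $E\in[0,\lambda]$ for which $[E,E+t]$ contains no eigenvalue tends to $e^{-ct}$. The gap straddling $\lambda$ is $o(\lambda)$, by \eqref{eq:weyl}. Hence for every $t>0$
\[
\frac1\lambda\sum_{\bl_j\le\lambda}(\bl_{j+1}-\bl_j-t)_+\xrightarrow{p}e^{-ct}.
\]
These functions of $t$ are convex, so their derivatives converge as well:
\[
\frac1\lambda\#\{j:\bl_j\le\lambda,\ \bl_{j+1}-\bl_j>t\}\xrightarrow{p}ce^{-ct}.
\]
The count is monotone in $t$ and in $\lambda$. We may therefore substitute $t=x/c$ and $\lambda=\bl_N=(1+o(1))N/c$. This gives \eqref{eq:gaps} for $x>0$, and the case $x=0$ follows by monotonicity. \qed

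\end{document}
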